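# Hypersurfaces of small degree which are not separably uniruled

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This note asks how large the dimension of a variety of degree $d$ has to be before the variety is forced to be separably uniruled. No assumption is made on the singularities. In characteristic zero the answer is classical: a variety of degree $d$ is uniruled if its dimension is at least $d-1$, and smooth hypersurfaces show that this is sharp.

In characteristic $p$, earlier work has concentrated on smooth varieties. A general Fano hypersurface is separably rationally connected [Zhu11; Chen-Zhu14]. So is every smooth one of index at least 2 if $p>d$ [Starr-Tian-Zong18; Starr-Tian19]. For small $p$, free curves may be forced to have high degree [Cheng24], and there is a smooth Fano fourfold with none at all [Waldron-Witaszek26]. See [Lehmann-Tanimoto26] for a survey. The singular examples of [Kollár95], which are not separably uniruled, are limits of hypersurfaces of dimension at most about $3d/2$. I know of no earlier example whose dimension is more than linear in its degree, and of no upper bound valid in every characteristic.

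We shall see that such a bound exists, but that it is not primitive recursive. The Ackermann functions are defined by
$$
A_0(r)=r+1,\qquad A_{j+1}(r)=\underbrace{A_j\circ\dots\circ A_j}_{r\text{ times}}\,(r).
$$
Thus $A_1(r)=2r$, $A_2(r)=2^rr$, and $A_3(r)$ is at least a tower of $r$ twos. The function $j\mapsto A_j(j)$ eventually exceeds every primitive recursive function.

**1.1 Theorem.** *Let $k$ be an algebraically closed field of characteristic $p>0$. Assume that $d=1+p+\dots+p^j\ge 9$ and*
$$
d-1\le n\le A_j(d-1)-2.
$$
*Then there is a hypersurface $X\subset\mathbb P^{n+1}_k$ of degree $d$ such that*

*(1.1.1) $\operatorname{Sing}X$ has codimension $d-2$ in $X$; in particular $X$ is a normal Fano variety;*

*(1.1.2) $X$ is unirational;*

*(1.1.3) $X$ is not separably uniruled.*

For instance, in characteristic 2 there are such hypersurfaces of degree 15 whose dimension exceeds a tower of 14 twos. In the opposite direction we have:

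**1.2 Theorem.** *For every $d$ there is an integer $N(d)$ with the following property. Let $X$ be a projective variety of degree at most $d$ over an algebraically closed field of any characteristic, with $\dim X>N(d)$. Then*

*(1.2.1) $X$ is separably uniruled;*

*(1.2.2) a birational model of $X$ maps onto a variety of dimension at most $N(d)$, with all closed fibers integral and separably rationally connected.*

Let $N_p(d)$ be the largest dimension of a projective variety of degree at most $d$, in characteristic $p$, which is not separably uniruled. For $d\geq 2$ we have $N_0(d)=d-2$.

**1.3 Corollary.** *Let $p>0$. Then $N_p(d)$ is finite for every $d$, but it is not bounded by any primitive recursive function of $d$.*

*Proof.* Finiteness is (1.2.1). Set $d_j=1+p+\dots+p^j$, a primitive recursive function of $j$. By (1.1), $N_p(d_j)+2\ge A_j(d_j-1)\ge A_j(j)$ for $j\ge3$. ∎

**1.3.1 Remark.** The two bounds are not shown to match. The proof of (1.2) gives no explicit value for $N(d)$, and I do not know if the level $j\approx\log_pd$ in (1.1) is the true one. Also, the hypersurfaces in (1.1) are all singular.

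**1.4 Outline of the proofs.** The equation in (1.1) has the form
$$
f(x_0,\dots,x_m)+x_0Q_0^p+\dots+x_mQ_m^p=0,\qquad m=d-2,
$$
where $f$ is general and the $Q_i$ involve the remaining variables.

Section 2 uses differential forms to show that $(x_0:\dots:x_m)$ is constant along the curves of any separable uniruling. This is the method of [Kollár95], in the relative form of [Kollár96b, 3.1]. It reduces the problem to one about the generic fiber, which is defined over an imperfect field. As no resolution of $X$ is at hand, the regularity of the forms is checked directly on the curves.

Section 3 deals with the generic fiber. If $\sum x_iQ_i^p$ and the $x_i$ are constant, then so are the $Q_i$. This observation is familiar from quasilinear forms and separably closed fields; compare [Kollár02, Example 17; Totaro08]. The new point is to iterate it. Each $Q_i$ again has the same shape, and every variable which has been shown to be constant is used as a coefficient from then on. This reproduces the recursion defining $A_j$. Theorem (1.1) is proved in section 4.

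For (1.2) we use [Ananyan-Hochster20] to write the equation of a hypersurface in terms of boundedly many forms whose differentials are independent outside a set of large codimension. Such decompositions were applied to unirationality in [Erman-Riedl24]. Section 5 constructs separable families of rational curves in the fibers of these forms, and section 6 completes the proof.

**1.5 Terminology.** The ground field $k$ is algebraically closed and varieties are integral. Differentials are taken over $k$ and denoted by $\mathrm d$.

A variety $X$ of dimension $n$ is *separably uniruled* if there is a dominant separable rational map $Y\times\mathbb P^1\dashrightarrow X$ with $\dim Y=n-1$. It is *separably rationally connected* if there is a rational map $Y\times\mathbb P^1\dashrightarrow X$, for some variety $Y$, such that the induced map $Y\times\mathbb P^1\times\mathbb P^1\dashrightarrow X\times X$ is dominant and separable. Both are birational properties; cf. [Kollár96a, IV.1 and IV.3].

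In sections 2–4 the characteristic is $p>0$. There $L$ denotes a finitely generated extension of $k$, and $E=L(t)$ is the function field of $\mathbb P^1_L$.

## 2. Differential forms along rational curves

We first choose the form $f$.

**2.1 Lemma.** *Let $m\ge7$, and let $d\ge2$ be prime to $p$. A general form $f(x_0,\dots,x_m)$ of degree $d$ has the following properties.*

*(2.1.1) The partial derivatives of $f$ have no common zero in $\mathbb P^m$.*

*(2.1.2) For each $l$, the $m\times m$ Hessian matrix of $f|_{x_l=1}$ has rank at least 3 at every point of $\mathbb A^m$.*

*Proof.* A general hypersurface is smooth, so (2.1.1) follows from Euler's formula.

Fix $l$ and a point of $\mathbb A^m$. Taking the Hessian at this point is a linear map from the space of forms onto the symmetric matrices if $p\ne2$, and onto the alternating matrices if $p=2$. The matrices of rank at most 2 have codimension $\binom{m-1}2$, respectively $\binom{m-2}2$. Both numbers exceed $m$. Letting the point vary, we see that the forms violating (2.1.2) are not dense. ∎

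**2.2 Proposition.** *Assume that $d\equiv1 \pmod p$ and $d\ge m+2$, and let $f$ satisfy (2.1.2). Let $\xi_0,\dots,\xi_m\in E^*$ and $u_0,\dots,u_m\in E$ satisfy*
$$
f(\xi)+\sum_{i=0}^m\xi_iu_i^p=0. \tag{2.2.1}
$$
*Assume that the $\mathrm d(\xi_i/\xi_0)$ span a subspace of $\Omega^1_E$ of dimension at least $m-1$. Then $\xi_i/\xi_0\in L$ for every $i$.*

*Proof.* Set
$$
g_i=\frac{\partial f}{\partial x_i}(\xi)+u_i^p .
$$
For $\lambda\in E^*$ we may replace $(\xi,u)$ by $(\lambda\xi,\lambda^{(d-1)/p}u)$. This rescaling preserves the hypotheses and multiplies each $g_i$ by $\lambda^{d-1}$.

Suppose that we have rescaled so that $\xi_l=1$. Let $H$ be the Hessian of $f|_{x_l=1}$, evaluated at $\xi$. Since $p$-th powers have zero differential, we get
$$
\sum_{h\ne l}g_h\,\mathrm d\xi_h=0
\qquad\text{and}\qquad
\mathrm dg_i=\sum_{h\ne l}H_{ih}\,\mathrm d\xi_h\quad(i\ne l). \tag{2.2.2}
$$
Up to scalars, the $m$ forms $\mathrm d\xi_h$ satisfy at most one linear relation, and $H$ has rank at least 3. Therefore:

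(2.2.3) If $\xi_l=1$, the $\mathrm dg_i$ with $i\ne l$ span a space of dimension at least 2. In particular these $g_i$ are not all zero.

For an arbitrary scaling, put
$$
\omega_i=\xi_l^{\,m}\bigwedge_{h\ne i,l}\mathrm d(\xi_h/\xi_l)\in\Omega_E^{m-1}\qquad(l\ne i).
$$
Up to sign this is independent of $l$, since it comes from the standard generator of $\Omega^{m-1}_{\mathbb P^{m-1}}(m)$. Rescaling multiplies it by $\lambda^m$.

Given $i\neq i'$, choose $l\ne i,i'$ and normalize $\xi_l=1$. Wedging the first relation of (2.2.2) with $\bigwedge_{h\ne i,i',l}\mathrm d\xi_h$ gives $g_i\omega_{i'}=\pm g_{i'}\omega_i$. Hence there is a form $\omega\in\Omega^{m-1}_E$ such that
$$
\omega_i=\pm g_i\,\omega\quad\text{for every } i.
$$
Some $\omega_i$ is nonzero by hypothesis, so $\omega\ne0$. Rescaling multiplies $\omega$ by $\lambda^{-e}$, where $e=d-m-1\ge1$. Thus for a monomial $\mu$ of degree $e$, the form $\mu(\xi)\omega$ does not depend on the scaling.

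**2.2.4 Claim.** *The form $\mu(\xi)\omega$ is regular at every closed point of $\mathbb P^1_L$.*

Let $\mathcal O$ be the local ring of such a point, $v$ its valuation and $\pi$ a uniformizer. Rescale so that all $\xi_h\in\mathcal O$ and $\xi_l=1$ for some $l$. It is enough to show that $\omega\in\Omega^{m-1}_{\mathcal O}$.

Choose $i\ne l$ for which $\nu=v(g_i)$ is minimal. By (2.2.3) $\nu$ is finite, and
$$
\omega=\pm g_i^{-1}\bigwedge_{h\ne i,l}\mathrm d\xi_h .
$$
If $\nu\le0$ we are done, so assume that $\nu\ge1$.

By (2.1.2), some $3\times3$ minor of $H$ is a unit of $\mathcal O$. Using (2.2.2), we can therefore express every $\mathrm d\xi_h$ as an $\mathcal O$-linear combination of three fixed forms $\mathrm dg_a$ (with $a\neq l$) and $m-3$ fixed forms $\mathrm d\xi_b$. A nonzero wedge product of $m-1$ of these $m$ forms contains at least two of the $\mathrm dg_a$. Write $g_a=\pi^\nu\gamma_a$ with $\gamma_a\in\mathcal O$. Then
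$$
\mathrm dg_a=\pi^\nu\,\mathrm d\gamma_a+\nu\pi^{\nu-1}\gamma_a\,\mathrm d\pi,
\qquad\text{hence}\qquad
\mathrm dg_a\wedge\mathrm dg_{a'}\in\pi^{2\nu-1}\Omega^2_{\mathcal O}.
$$
Thus $\omega\in\pi^{\nu-1}\Omega^{m-1}_{\mathcal O}$, which proves the claim.

Since $\mathbb P^1_L=\operatorname{Spec}L\times_k\mathbb P^1$, we have
$$
\Omega^{m-1}_{\mathbb P^1_L}\cong\bigl(\Omega_L^{m-1}\otimes_L\mathcal O_{\mathbb P^1_L}\bigr)\oplus\bigl(\Omega_L^{m-2}\otimes_L\mathcal O_{\mathbb P^1_L}(-2)\bigr),
$$
and the space of global sections of this sheaf is $\Omega_L^{m-1}$. So $\xi_0^e\,\omega$ and $\xi_0^{e-1}\xi_i\,\omega$ are nonzero elements of $\Omega^{m-1}_L$. Comparing their coordinates in an $L$-basis gives $\xi_i/\xi_0\in L$. ∎

## 3. Iterated quasilinear forms

**3.1 Definition.** For $j\ge0$ and $r\ge1$, define polynomials in the variables $x_0,x_1,\dots$ by
$$
P_{0,r}=x_r,\qquad P_{j+1,r}=\sum_{i=0}^{r-1}x_i\,\bigl(P_{j,r_i}\bigr)^p,
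\qquad\text{where } r_0=r,\quad r_{i+1}=A_j(r_i).
$$
Note that $r_r=A_{j+1}(r)$. For example,
$$
P_{2,2}=x_0\,(x_0x_2^p+x_1x_3^p)^p+x_1\,(x_0x_4^p+x_1x_5^p+x_2x_6^p+x_3x_7^p)^p .
$$
By induction on $j$, the polynomial $P_{j,r}$ is homogeneous of degree $1+p+\dots+p^j$, and
$$
P_{j,r}=\sum_{h=r}^{A_j(r)-1}\mu_h\,x_h^{p^j}, \tag{3.1.1}
$$
where $\mu_h$ is a monomial in $x_0,\dots,x_{h-1}$.

**3.2 Proposition.** *Let $\xi_0,\dots,\xi_q\in E$ be linearly independent over $E^p$, and set $\xi_h=0$ for $h>q$. Assume that $\xi_0,\dots,\xi_{r-1}$ and $P_{j,r}(\xi)$ lie in $L$. Then $\xi_h\in L$ for every $h<A_j(r)$.*

*Proof.* We use induction on $j$, for all $r$ at once. The case $j=0$ is clear. Assume the assertion for $j$, and suppose that $\xi_0,\dots,\xi_{r-1}$ and $P_{j+1,r}(\xi)$ lie in $L$. If $r>q$ there is nothing to prove, so let $r\le q$.

Set $w_i=P_{j,r_i}(\xi)$. For $a\in k$, let $\sigma_a$ be the $L$-automorphism $t\mapsto t+a$ of $E$. It fixes $\xi_0,\dots,\xi_{r-1}$ and $\sum_{i<r}\xi_iw_i^p$. Hence
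$$
\sum_{i=0}^{r-1}\xi_i\,(w_i-\sigma_aw_i)^p=0 .
$$
By linear independence, $\sigma_aw_i=w_i$ for all $a$ and $i$. An element of $E\setminus L$ generates over $L$ a subfield of finite index in $E$, so it is fixed by only finitely many $L$-automorphisms. Therefore every $w_i$ lies in $L$.

Now apply the inductive hypothesis to $w_0,\dots,w_{r-1}$ in turn. If $\xi_h\in L$ for $h<r_i$, then $w_i\in L$ implies that $\xi_h\in L$ for $h<A_j(r_i)=r_{i+1}$. After $r$ steps we reach $r_r=A_{j+1}(r)$. ∎

## 4. The hypersurfaces

**4.1 Construction.** Let $d,j,n$ be as in (1.1), and set $m=d-2\ge7$. Choose $f(x_0,\dots,x_m)$ of degree $d$ as in (2.1). Let $X\subset\mathbb P^{n+1}$ be defined by
$$
F=f(x_0,\dots,x_m)+P_{j,m+1}(x_0,\dots,x_{n+1},0,0,\dots).
$$
The assumption on $n$ says that $m+1<n+1<A_j(m+1)$. As $j\ge1$, we can write
$$
F=f+\sum_{i=0}^mx_iQ_i^p .
$$
By (3.1.1), each $Q_i$ vanishes on the $m$-plane $\Lambda=(x_{m+1}=\dots=x_{n+1}=0)$. The partial derivatives are
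$$
\frac{\partial F}{\partial x_i}=\frac{\partial f}{\partial x_i}+Q_i^p\quad(i\le m),
\qquad
\frac{\partial F}{\partial x_i}=0\quad(i>m). \tag{4.1.1}
$$

**4.2 Proof of (1.1.1).** Since $p\nmid d$, the singular locus of $X$ is the common zero set of the first $m+1$ derivatives. So it is nonempty and has codimension at most $m+1$ in $\mathbb P^{n+1}$. By (2.1.1) it is disjoint from $\Lambda$, so the codimension is exactly $m+1$. Thus $\operatorname{Sing}X$ has codimension $m=d-2$ in $X$.

A connected hypersurface which is regular in codimension 1 is normal and integral. Finally, $-K_X=\mathcal O_X(n+2-d)$ is ample. ∎

From now on, $\xi_i\in k(X)$ denotes the restriction of $x_i/x_0$. All the $\xi_i$ are nonzero, since $X$ is not a hyperplane.

**4.3 Proof of (1.1.2).** By (3.1.1), the only term of $F$ which involves $x_{n+1}$ is $\mu_{n+1}x_{n+1}^{p^j}$. Hence $\xi_{n+1}^{p^j}\in k(\xi_1,\dots,\xi_n)$. So $\xi_1,\dots,\xi_n$ are algebraically independent, and $k(X)$ is contained in the rational function field $k(\xi_1^{1/p^j},\dots,\xi_n^{1/p^j})$. ∎

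**4.4 Proof of (1.1.3).** Assume that $X$ is separably uniruled. Then $k(X)$ has a finite separable extension $E=L(t)$, where $L$ has transcendence degree $n-1$. Let $g_i=(\partial F/\partial x_i)(\xi)$.

By separability, $\Omega^1_E=E\otimes_{k(X)}\Omega^1_{k(X)}$. By (4.1.1), this space is generated by $\mathrm d\xi_1,\dots,\mathrm d\xi_{n+1}$, subject to the single relation
$$
g_1\,\mathrm d\xi_1+\dots+g_m\,\mathrm d\xi_m=0. \tag{4.4.1}
$$
Hence (2.2) applies with $u_i=Q_i(\xi)$, and it gives $\xi_0,\dots,\xi_m\in L$. Consequently
$$
P_{j,m+1}(\xi_0,\dots,\xi_{n+1},0,\dots)=-f(\xi_0,\dots,\xi_m)\in L.
$$

Next we check that $\xi_0=1,\xi_1,\dots,\xi_{n+1}$ are linearly independent over $E^p$. Suppose that $\sum b_i^p\xi_i=0$ is a nontrivial relation. Then $b_i\ne0$ for some $i\ge1$. Differentiating gives $\sum_{i\ge1}b_i^p\,\mathrm d\xi_i=0$, which must be a nonzero multiple of (4.4.1). So there is a $\lambda\in E$ with $g_i=\lambda b_i^p$ for $1\le i\le m$. The forms $\mathrm dg_i=b_i^p\,\mathrm d\lambda$ then span a space of dimension at most 1, contradicting (2.2.3).

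We can therefore apply (3.2) with $q=n+1$ and $r=m+1$. Since $n+1<A_j(m+1)$, every $\xi_i$ lies in $L$. Thus $k(X)\subset L$, which is impossible because $L$ has transcendence degree $n-1$. ∎

## 5. Rational curves in the fibers of a polynomial map

From now on the characteristic is arbitrary. We start with a standard remark.

**5.1 Lemma.** *Let $u:Y\times\mathbb P^1\dashrightarrow X$ be dominant and separable, with $Y$ a variety of any dimension. If $u$ is nonconstant on a general $\{y\}\times\mathbb P^1$, then $X$ is separably uniruled.*

*Proof.* We have $k(X)\subset k(Y)(t)$ and $k(X)\not\subset k(Y)$. In characteristic $p$, replace $t$ by $t^{p^a}$, where $a$ is maximal with $k(X)\subset k(Y)(t^{p^a})$. The extension remains separable, and now $\partial/\partial t$ is nonzero on $k(X)$.

At a general point $(y,t_0)$, the tangent map of $u$ is surjective and does not kill $\partial/\partial t$. Hence there is a smooth locally closed subvariety $Y'\subset Y$ through $y$, of dimension $\dim X-1$, such that $Y'\times\mathbb P^1\dashrightarrow X$ is étale at $(y,t_0)$. ∎

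**5.2 Proposition.** *Let $d\ge2$ and $s\geq 1$. Let $G_1,\dots,G_s$ be forms of degrees $1\le d_i\le d$ on a vector space $V$, and assume that all closed fibers of $G=(G_1,\dots,G_s):V\to\mathbb A^s$ are integral. Assume also that there is a linear subspace $U\subset V$ of dimension $2sd^2$ such that*
$$
\mathrm dG_1(v),\dots,\mathrm dG_s(v)\in V^*
$$
*are linearly independent for every $v\in U\setminus\{0\}$. Then:*

*(5.2.1) every closed fiber of $G$ is separably rationally connected;*

*(5.2.2) if $B\subset\mathbb A^s$ is a closed subvariety and $G^{-1}(B)$ is integral, then $G^{-1}(B)$ is separably uniruled.*

*Proof.* Let $R_e$ be the space of polynomials in $t$ of degree at most $e$. We work in the space $\mathcal P=V\otimes R_d$ of polynomial curves in $V$. Set $T=\bigoplus_iR_{dd_i-2}$. For $\varphi\in\mathcal P$, consider the linear map
$$
D_\varphi:V\otimes R_{d-2}\to T,\qquad \psi\mapsto\bigl(\mathrm dG_i(\varphi(t))(\psi(t))\bigr)_i .
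$$
Let $\mathcal N\subset\mathcal P$ be the closed set where $D_\varphi$ is not surjective. We estimate it by testing against linear functionals on $T$, as is also done in the circle method approach to free curves [Browning-Sawin23].

**5.2.3 Claim.** $\operatorname{codim}\mathcal N>\sum_i(dd_i+1)$.

The set $\mathcal N$ is the image of
$$
J=\{(\varphi,[\lambda])\in\mathcal P\times\mathbb P(T^*):\lambda\circ D_\varphi=0\},
$$
where $\mathbb P(T^*)$ is the space of lines in $T^*$. Fix $\lambda=(\lambda_1,\dots,\lambda_s)\ne0$, and let $J_\lambda\subset\mathcal P$ be the fiber of $J$ over $[\lambda]$.

Since $d_i\le d$, the subspaces $t^{a(d_i-1)}R_{d-2}$ for $0\le a\le d$ span $R_{dd_i-2}$. So we can find $0\le a\le d$ and $\rho\in R_{d-2}$ such that the numbers $\lambda_i(t^{a(d_i-1)}\rho)$ are not all zero. For $v\in U\setminus\{0\}$ and $w\in V$,
$$
\lambda\bigl(D_{t^av}(\rho w)\bigr)=\sum_i\lambda_i\bigl(t^{a(d_i-1)}\rho\bigr)\,\mathrm dG_i(v)(w).
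$$
By the choice of $U$, this is nonzero for some $w$. Hence $J_\lambda$ meets the linear space $t^aU$ at most in the origin. If it contains the origin, its dimension there is at most $\dim\mathcal P-2sd^2$. It follows that at any of its points of the form $(0,[\lambda])$, the dimension of $J$ is at most
$$
\dim\mathcal P-2sd^2+\dim T-1 .
$$

The group $\mathbb G_m$ acts on $J$ by $\tau\cdot(\varphi,[\lambda_i])=(\tau\varphi,[\tau^{1-d_i}\lambda_i])$ and preserves each irreducible component. Letting $\tau\to0$, we see that every component contains a point of the form $(0,[\lambda])$. So the bound holds for $\dim J$. As $\dim T=\sum_i(dd_i-1)$ and $2sd^2\ge2\sum_idd_i$, the claim follows.

Now consider the morphism
$$
\Phi:\mathcal P\to V\times V\times\bigoplus_i R_{dd_i}/R_1,\qquad
\varphi\mapsto\bigl(\varphi(0),\ \varphi(1),\ G(\varphi(t))\bmod R_1\bigr).
$$
Its first two components form a linear surjection with kernel $t(t-1)(V\otimes R_{d-2})$. The tangent map of $\Phi$ at $\varphi$ sends $t(t-1)\psi$ to $(0,0,t(t-1)D_\varphi\psi)$. Multiplication by $t(t-1)$ identifies $R_{e-2}$ with $R_e/R_1$. Therefore $\Phi$ is smooth outside $\mathcal N$.

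Put $Z=V\times_{\mathbb A^s}V$ and $M=\Phi^{-1}(Z\times\{0\})\setminus\mathcal N$. By base change,
$$
(\mathrm{ev}_0,\mathrm{ev}_1):M\to Z\quad\text{is smooth.} \tag{5.2.4}
$$
A polynomial of degree at most 1 with equal values at 0 and 1 is constant. So the points of $M$ are the curves $\varphi\notin\mathcal N$ which lie in a fiber of $G$.

Every closed fiber $W$ of $G$ contains such a curve. Indeed, the curves lying in $W$ are cut out in $\mathcal P$ by $\sum_i(dd_i+1)$ equations, and they include the constant ones. By (5.2.3), they cannot all lie in $\mathcal N$.

Restricting (5.2.4) over $W\times W$, we get a nonempty family of curves in $W$ whose two-point evaluation map is smooth. This proves (5.2.1).

For (5.2.2), let $\varphi\in M$. Evaluating the surjection $D_\varphi$ at $t=1$ shows that $G$ is smooth at $\varphi(1)$. So the first projection $Z\to V$ is smooth at $(\varphi(0),\varphi(1))$. By (5.2.4), $\mathrm{ev}_0:M\to V$ is smooth.

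Let $X=G^{-1}(B)$. The image of $\mathrm{ev}_0$ is open and meets $X$, so it contains a smooth point $x$ of $X$. The fiber of $G$ through $x$ has positive dimension, since $\dim V>s$. As (5.2.4) is an open map, there is a $\varphi\in M$ with $\varphi(0)=x\ne\varphi(1)$.

Let $Y$ be the component through $\varphi$ of the smooth scheme $\mathrm{ev}_0^{-1}(X_{\mathrm{sm}})$. The evaluation map $Y\times\mathbb A^1\to X$ is nonconstant on a general $\{y\}\times\mathbb A^1$. It is dominant and separable, because its restriction to $Y\times\{0\}$ is smooth. Now apply (5.1). ∎

## 6. Varieties of large dimension

We need the following form of [Ananyan-Hochster20, Theorem A(b)].

**6.1 Theorem.** *For all positive integers $\eta,s,d$ there is an integer $\alpha(\eta,s,d)$, independent of the algebraically closed field and of the number of variables, with the following property. Let $G_1,\dots,G_s$ be linearly independent forms of positive degrees at most $d$. Assume that no nonzero homogeneous linear combination of them lies in an ideal generated by at most $\alpha(\eta,s,d)$ forms of strictly smaller positive degree. Then $G_1,\dots,G_s$ is a regular sequence which generates a prime ideal, and the singular locus of the affine variety $(G_1=\dots=G_s=0)$ has codimension greater than $\eta$ in it.* ∎

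The usual regularization procedure allows $\eta$ to depend on $s$.

**6.2 Corollary.** *For every $d$ there is an integer $s(d)$, independent of the field and of the number of variables, with the following property. Every nonconstant polynomial of degree at most $d$ lies in a subalgebra $k[G_1,\dots,G_s]$, where $s\le s(d)$ and the $G_i$ are forms of positive degrees at most $d$ which satisfy the conclusion of (6.1) with $\eta=2sd^2$.*

*Proof.* Start with the list of the nonzero homogeneous components of positive degree. Suppose that the current list $G_1,\dots,G_s$ fails the hypothesis of (6.1) with $\eta=2sd^2$. Then a nonzero linear combination of the members of some degree $e$ is a sum of at most $\alpha(2sd^2,s,d)$ products of two forms of degree less than $e$.

Remove one member which occurs in this combination, add all the factors to the list, and discard linearly dependent forms. The new list generates an algebra containing the old one.

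Let $s_e$ be the number of forms of degree $e$ in the list. Each step decreases $(s_d,\dots,s_1)$ lexicographically. Given the old vector, there are only finitely many possibilities for the new one. The lexicographic order is a well-ordering, so by induction the process stops, with a list whose length is bounded in terms of the initial vector. There are only finitely many initial vectors. ∎

**6.3 Proof of (1.2).** We may assume that $d\ge2$. Set $N(d)=2s(d)d^2$.

By a general projection, $X$ is birational to a hypersurface of degree at most $d$. So we may replace $X$ by an affine hypersurface $(F=0)\subset V$, where $F$ is irreducible of degree at most $d$ and $\dim V>N(d)$. Write $F=h(G_1,\dots,G_s)$ as in (6.2). We verify the hypotheses of (5.2).

For $b\in k^s$, the leading forms of the polynomials $G_i-b_i$ are a regular sequence. Hence the associated graded ring of $k[V]/(G_1-b_1,\dots,G_s-b_s)$ for the degree filtration is the domain $k[V]/(G_1,\dots,G_s)$. So every closed fiber of $G$ is integral, and in particular nonempty.

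Let $\Sigma\subset V$ be the closed cone where $\mathrm dG_1,\dots,\mathrm dG_s$ are linearly dependent. Then $\Sigma\cap G^{-1}(0)$ is the singular locus of $G^{-1}(0)$. If $\Sigma$ is nonempty, all its components pass through the origin, so
$$
\dim\Sigma-s\le\dim\operatorname{Sing}G^{-1}(0)<\dim V-s-2sd^2 .
$$
Whether or not $\Sigma$ is empty, a general linear subspace $U\subset V$ of dimension $2sd^2$ therefore meets $\Sigma$ at most in the origin. Thus (5.2) applies.

The $G_i$ are algebraically independent and $F$ is irreducible, so $h$ is irreducible. Hence $B=(h=0)\subset\mathbb A^s$ is a variety of dimension $s-1\le N(d)$, and $X=G^{-1}(B)$. Now (1.2.1) follows from (5.2.2), and (1.2.2) follows from (5.2.1) applied to the fibers of $X\to B$. ∎

## References

[Ananyan-Hochster20] T. Ananyan and M. Hochster, Small subalgebras of polynomial rings and Stillman's conjecture, J. Amer. Math. Soc. 33 (2020); arXiv:1610.09268.

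[Browning-Sawin23] T. Browning and W. Sawin, Free rational curves on low degree hypersurfaces and the circle method, Algebra Number Theory 17 (2023).

[Chen-Zhu14] Q. Chen and Y. Zhu, Very free curves on Fano complete intersections, arXiv:1311.7189.

[Cheng24] R. Cheng, Free curves in Fano hypersurfaces must have high degree, arXiv:2404.17341.

[Erman-Riedl24] D. Erman and E. Riedl, A transfer principle for unirationality, arXiv:2410.20051.

[Kollár95] J. Kollár, Nonrational hypersurfaces, J. Amer. Math. Soc. 8 (1995).

[Kollár96a] J. Kollár, Rational curves on algebraic varieties, Springer, 1996.

[Kollár96b] J. Kollár, Nonrational covers of $\mathbb{CP}^m\times\mathbb{CP}^n$, preprint, 1996.

[Kollár02] J. Kollár, Unirationality of cubic hypersurfaces, arXiv:math/0005146.

[Lehmann-Tanimoto26] B. Lehmann and S. Tanimoto, Geometric Manin's conjecture in characteristic $p$, arXiv:2601.09227.

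[Starr-Tian19] J. Starr and Z. Tian, Separable rational connectedness and weak approximation in positive characteristic, arXiv:1907.07041.

[Starr-Tian-Zong18] J. Starr, Z. Tian and R. Zong, Weak approximation for Fano complete intersections in positive characteristic, arXiv:1811.02466.

[Totaro08] B. Totaro, Birational geometry of quadrics in characteristic 2, J. Algebraic Geom. 17 (2008).

[Waldron-Witaszek26] J. Waldron and J. Witaszek, An irregular smooth Fano fourfold in positive characteristic, arXiv:2609.29924.

[Zhu11] Y. Zhu, Fano hypersurfaces in positive characteristic, arXiv:1111.2964.
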